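\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\ot}{\widetilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mb}{\mathbf{B}}
\newcommand{\mc}{\mathbf{C}}
\newcommand{\mh}{\mathbf{H}}
\newcommand{\mz}{\mathbf{Z}}
\newcommand{\mL}{\mathbf{\Lambda}}
\newcommand{\mP}{\mathbf{\Pi}}
\newcommand{\mF}{\mathbf{\Phi}}
\newcommand{\code}[1]{\texttt{#1}}

\title{Slack Tracking:\\ Solving Linear Programs in
$\ot\big((\mathrm{rank}^{1/3+\epsilon}\,\nnz+\poly(\mathrm{rank}))L\big)$ Time}
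\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm for linear programs with $m$ constraints, $n$ variables, constraint matrix $\ma$ and bit complexity $L$. For every fixed $\epsilon>0$ it uses
$\ot\big((\nnz(\ma)^{2/3}(mn)^{1/3}n^{\epsilon}+n^{O_\epsilon(1)})L\big)$
arithmetic operations, which is at most $\ot((n^{1/3+\epsilon}\,\nnz(\ma)+n^{O_\epsilon(1)})L)$. A variant that does not use fast matrix multiplication needs $\ot((n^{2/5}\,\nnz(\ma)+n^{5.4})L)$ operations.

These bounds lower, by a polynomial factor, the coefficient $\sqrt n$ of $\nnz(\ma)L$ in the running time of Lee and Sidford. The first also improves on the $\ot((mn+n^{2.5})L)$ bound of van den Brand et al.\ when the average row has $n^{1-\Omega(1)}$ nonzeros. Our additive terms are larger than theirs, so the improvements are for tall programs.
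\end{abstract}

\section{Introduction}

Let $\ma\in\R^{m\times n}$ have rank $n$, and let $b\in\R^m$ and $c\in\R^n$. We study the linear program
\begin{equation}\label{eq:lp}
\min_{x\in\R^n\,:\,\ma x\ge b}c^Tx
\end{equation}
when there are many more constraints than variables. Least squares regression with such a matrix takes $\ot(\nnz(\ma)+\poly(n))$ time. For linear programming it is open how large the factor multiplying $\nnz(\ma)$ has to be.

Lee and Sidford \cite{LS13} showed that $\ot(\sqrt nL)$ is enough.\footnote{Here $L$ is the bit complexity of \eqref{eq:lp}. For approximate solutions it can be replaced by the logarithm of a condition number divided by the accuracy; see Section~\ref{sec:setup}.} Their interior point method takes $\ot(\sqrt nL)$ iterations and runs in time $\ot(\sqrt n(\nnz(\ma)+n^{\omega})L)$, where $\omega$ is the matrix multiplication exponent. Later work reduced the additive term and obtained nearly linear time for tall dense matrices. To our knowledge, the term $\sqrt n\,\nnz(\ma)L$ has not been improved for general sparse matrices.

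In this paper we improve it. We show in Theorem~\ref{thm:main} that for every fixed $\epsilon>0$, \eqref{eq:lp} can be solved in time
\begin{equation}\label{eq:result}
\ot\Big(\big(\nnz(\ma)^{2/3}(mn)^{1/3}n^{\epsilon}+n^{O_\epsilon(1)}\big)L\Big).
\end{equation}
If the average row has $k$ nonzeros, the coefficient of $\nnz(\ma)L$ drops from $\min\{\sqrt n,\,n/k\}$ to $(n/k)^{1/3}n^\epsilon$. For example, the leading term goes from $m\sqrt nL$ to $mn^{1/3+\epsilon}L$ for constant $k$, and from $mnL$ to $mn^{2/3+\epsilon}L$ for $k=\sqrt n$.

The bound \eqref{eq:result} relies on fast rectangular matrix multiplication. Without any fast matrix multiplication we obtain $\ot((n^{2/5}\,\nnz(\ma)+n^{5.4})L)$. When $m\ge n^5$ and $k\le\sqrt n$, this already saves a factor $n^{1/10}$ over the interior point bounds.

These are bounds on sequential running time. We do not improve the parallel depth of \cite{LS13}, or the running time when $m$ is close to $n$.

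\subsection{Previous Work}

Renegar's method \cite{Ren88} solves \eqref{eq:lp} with $O(\sqrt mL)$ linear systems. Lee and Sidford \cite{LS13,LS19} reduced the number to $\ot(\sqrt nL)$, and then reduced the amortized cost of each system to $\ot(\nnz(\ma)+n^2)$ \cite{LS15}. Cohen, Lee and Song \cite{CLS19} brought the cost of nearly square programs close to that of matrix multiplication. For tall programs, van den Brand, Lee, Sidford and Song \cite{BLSS20} used sketches to find the slacks that change in each iteration. This led to the running time $\ot((mn+n^{2.5})L)$ \cite{BLL21}, which does not benefit from sparsity. Nearly linear time is known for tall problems with at most two nonzeros per row, where graph techniques apply; see \cite{JLSZ26} and the references there.

A different approach is due to Clarkson \cite{Cla95}. It makes $\ot(n)$ passes over $\ma$ and solves a program with $O(n^2)$ constraints after each pass. The number of passes does not depend on $L$. With the recent strongly polynomial algorithms (see \cite{LTF26}), the cost of the small programs does not either. On very sparse matrices this method remains preferable to ours once $L$ exceeds about $n^{2/3}$.

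\begin{center}
\begin{tabular}{|c|l|l|}
\hline
Year & Author & Running time, up to logarithmic factors\\
\hline\hline
1995 & Clarkson \cite{Cla95} & $n\,\nnz(\ma)+\poly(n)L$\\ \hline
2013 & Lee and Sidford \cite{LS13} & $(\sqrt n\,\nnz(\ma)+n^{\omega+1/2})L$\\ \hline
2015 & Lee and Sidford \cite{LS15} & $(\sqrt n\,\nnz(\ma)+n^{2.5})L$\\ \hline
2021 & van den Brand et al.\ \cite{BLL21} & $(mn+n^{2.5})L$\\ \hline
2026 & This paper & $(n^{2/5}\,\nnz(\ma)+n^{5.4})L$\\ \hline
2026 & This paper & $(\nnz(\ma)^{2/3}(mn)^{1/3}n^\epsilon+n^{O_\epsilon(1)})L$\\ \hline
\end{tabular}
\end{center}

The exponent $1/3$ is familiar from the width reduction method of Christiano et al.\ \cite{CKMST11}. With Lewis weights, $\ell_\infty$ regression can be approximated using $\ot(n^{1/3})$ linear systems \cite{JLS22,ENV25}. Those results concern centrally symmetric bodies, and their cost is polynomial in the inverse accuracy. We treat arbitrary polytopes, with a logarithmic dependence on the accuracy.

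\subsection{Our Approach}

As in \cite{Ren88}, we turn the objective into a constraint $c^Tx\le\gamma$ and gradually lower $\gamma$. We take only $\ot(L)$ long steps. Each one reduces to finding $\ot(1)$ rough weighted analytic centers of the current polytope.

To find a center we fix a parameter $\rho$ and run $\rho$ rounds of Clarkson's reweighting scheme \cite{Cla95}. (Assadi \cite{Ass24} uses few rounds of this scheme in a similar spirit, for approximate matching.) Each round minimizes a potential subject to a sample of the constraints, and makes one pass over $\ma$. Measure slacks relative to their values at the current point. If no round produces a slack below $-\ot(\rho)$, then the average of the $\rho$ solutions is feasible after a mild shrinking. We enforce this condition by adding any constraint that breaks it and minimizing again. This is a form of width reduction \cite{CKMST11}.

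There may be far more than $\sqrt n$ such corrections, so we cannot afford a pass for each. However, the potential is strictly convex and the feasible set only shrinks. It follows that the total squared movement of the iterates is $\ot(n)$ at every time scale. If this held in a Euclidean norm in which the rows are unit vectors, it would be enough to read each row $\ot(n/\rho^2)$ times, and $\rho=n^{1/3}$ would balance the two costs.

The main difficulty is that the movement is bounded only in a Hellinger-type distance, in which large coordinates move cheaply. We give two data structures that track all slacks along such a sequence. They borrow dyadic time intervals and heavy hitters from \cite{BLSS20}, and sampling from the difference of two iterates from \cite{CJST19}. Movement bounds in entropic local norms also drive recent algorithms for matrix games \cite{KOS26}.

\subsection{Geometric Interpretation}

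A symmetric body lies within $\sqrt n$ times its John ellipsoid, while a simplex needs the factor $n$. The Euclidean calculation above requires the factor $\sqrt n$, so it fails for general polytopes. We use a different kind of rounding, which we call a \emph{frame}. It consists of $\ot(n)$ linear coordinates in which the unit $\ell_2$ ball is feasible and the optimum has $\ell_1$ norm $\ot(n)$. The cube and the simplex both have such coordinates. An entropy-like potential has range $\ot(n)$ on this $\ell_1$ ball, and this is the source of the Hellinger-type distance.

\subsection{Overview}

Sections~\ref{sec:notation} and~\ref{sec:prelim} contain notation and the known results that we use. Section~\ref{sec:center} shows how to center, given a frame and a data structure for the slacks. Section~\ref{sec:frames} uses centering to compute frames, and Section~\ref{sec:track} builds the data structures. Section~\ref{sec:alg} proves the main theorem.

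\section{Notation}\label{sec:notation}

\textbf{Vectors and Matrices:} Matrices are bold, and $a_i^T$ is row $i$ of $\ma$. We write $\|v\|_{\mh}=\sqrt{v^T\mh v}$ and $\mb^+=(\mb^T\mb)^{-1}\mb^T$, and $e_j$ is a standard basis vector. For real $\alpha$ we let $\alpha_+=\max\{\alpha,0\}$ and $\alpha_-=\max\{-\alpha,0\}$.

\medskip\noindent
\textbf{Running Times:} We count operations on real numbers, including square roots and logarithms, at unit cost. We let $M=\max\{(m+1)\lceil L\rceil,M_0\}$ for a large constant $M_0$, and $\ell=\log_2M$. The notation $\ot(\cdot)$ hides factors $\ell^{O(1)}$.

\medskip\noindent
\textbf{Probability:} An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $M^{-C}$, where the constant $C$ can be made as large as we wish. The algorithm depends on $M^{O(1)}$ such events, with an exponent independent of $C$. We therefore assume in the analysis that all of them hold.

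\section{Preliminaries}\label{sec:prelim}

\subsection{The Setup}\label{sec:setup}

We are given an accuracy $\delta\in(0,1)$, a point $x_{\rm in}$, and radii $0<r_1\le r_2$. The feasible region contains the Euclidean ball of radius $r_1$ about $x_{\rm in}$ and lies in the ball of radius $r_2$ about it. We put $L=\log_2(2r_2/(r_1\delta))$ and fix an optimal solution $x^*$. We may assume that $c$ and all rows of $\ma$ are nonzero. Corollary~\ref{cor:exact} treats integer data with no initial point.

We append the \emph{objective row} $-c^Tx\ge-\gamma$, where $\gamma$ will change during the algorithm. From now on $\ma$, $b$ and $m$ include this row, which at most doubles $\nnz(\ma)$. The \emph{slacks} are $s_i(x)=a_i^Tx-b_i$, and $P=\{x:\ma x\ge b\}$.

We divide the rows into \emph{classes}. The objective row is a class by itself, and the other rows are grouped by the value of $\lfloor\log_2\nnz(a_i)\rfloor$. Let $q=O(\ell)$ be the number of classes. For a row $i$ in a class of size $m'$ we put $\nu_i=1/(qm')$. Then $\nu$ is a probability distribution, and
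\begin{equation}\label{eq:rowcost}
\nnz(a_i)\le 2q\,\nu_i\,\nnz(\ma).
\end{equation}

\subsection{Tools}

We use the following known results. All dimensions and inverse accuracies in (T1)--(T5) are $M^{O(1)}$.

\begin{description}
\item[(T1) Lewis weights \cite{CP15}.] Let $\mc$ have rank $n$, $n$ columns and nonzero rows $c_i^T$. Its $\ell_1$ Lewis weights are the positive solution of $\bar u_i^2=c_i^T(\sum_jc_jc_j^T/\bar u_j)^{-1}c_i$. They satisfy $\bar u_i\le1$ and $\sum_i\bar u_i=n$. A vector $u$ with $\bar u\le u\le2\bar u$ can be computed w.h.p.\ in time $\ot(\nnz(\mc)+n^3)$. In particular $c_i^T(\sum_jc_jc_j^T/u_j)^{-1}c_i\le2u_i^2$.

\item[(T2) Matrix Chernoff bound \cite{Tro12}.] Let $v$ be a random vector such that $\mh=\E vv^T\succ0$ and $\|v\|^2_{\mh^{-1}}\le\phi$ always. For a large constant $C$, any $N\ge C\phi\ell$ independent copies satisfy $\sum_jv_jv_j^T\succeq\frac N2\mh$ w.h.p.

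\item[(T3) Johnson--Lindenstrauss sketches \cite{Ach03}.] A suitably scaled random sign matrix $\mP$ with $O(\ell)$ rows satisfies $\frac12\|v\|_2\le\|\mP v\|_2\le2\|v\|_2$ w.h.p., for each fixed $v$.

\item[(T4) Heavy hitters \cite{CCF02,LNNT16}.] For $\xi\in(0,1)$, one can sample in time $\ot(N\xi^{-2})$ a matrix $\mF$ with $\ot(\xi^{-2})$ rows and $N$ columns that has the following property. For each fixed $v$ with $\|v\|_2\le1$, given $\mF v$ one can compute in time $\ot(\xi^{-2})$ a sparse vector $v'$ with $\|v'-v\|_\infty\le\xi$ w.h.p.

\item[(T5) Cutting planes \cite{Vai96}.] Let $Q\subseteq\R^n$ be a compact convex set lying between the balls of radii $1/2$ and $M^{O(1)}$ about $0$. Let $f$ be convex with $|f|\le M^{O(1)}$ on $Q$. A deterministic algorithm finds $x\in Q$ with $f(x)\le\min_Qf+\xi$. It makes $O(n\ell)$ calls to a separation oracle for $Q$ and to a first-order oracle for $f$ on $Q$, and uses $\ot(n^4)$ further operations.

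\item[(T6) Rectangular matrix multiplication \cite{LR83}.] For every $\epsilon>0$ there is an integer $K\ge1$ such that an $n^K\times n$ matrix can be multiplied by an $n\times n$ matrix in $O(n^{K+1+\epsilon})$ operations.
\end{description}

We also use a standard uniform convergence bound, proved in Appendix~\ref{sec:app}.

\begin{lemma}[Sampling]\label{lem:sample}
Let $X$ be a subset of a Euclidean ball of radius $M^{O(1)}$ in dimension at most $2n$. Let $f_1,\dots,f_m:X\to[0,\phi]$ be $M^{O(1)}$-Lipschitz, and let $M^{-O(1)}\le\eta\le\phi$. Draw at least $Cn\ell\phi/\eta$ independent indices from a distribution on the rows, where $C$ is a large constant. Write $\E$ for the expectation and $\hE$ for the sample average. Then w.h.p., for all $x\in X$,
\[
\E f_i(x)\le2\,\hE f_i(x)+\eta\qquad\text{and}\qquad\hE f_i(x)\le2\,\E f_i(x)+\eta .
\]
\end{lemma}

\section{Weighted Centering}\label{sec:center}

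This section presents our main subroutine. We define frames (Section~\ref{sec:framedef}) and state what we need from the data structures (Section~\ref{sec:trackdef}). We then describe the subroutine (Section~\ref{sec:routine}) and analyze it (Sections~\ref{sec:iterates} and~\ref{sec:centerproof}).

\subsection{Frames}\label{sec:framedef}

We use a radius $R=\ot(n)$ that is fixed in Section~\ref{sec:frames}. Except in the running time analysis, we use only that $n\le R\le M^2$.

\begin{definition}[Frame]
A \emph{frame} for $P$ is a pair $F=(x_F,\mb)$, where $x_F$ has positive slacks and $\mb$ has $n$ columns and at most $R$ rows. Writing $\bar a_i=a_i/s_i(x_F)$, we require that for all $v\in\R^n$
\begin{equation}\label{eq:frame}
\max_i|\bar a_i^Tv|\le\|\mb v\|_2\qquad\text{and}\qquad n\sum_i\nu_i(\bar a_i^Tv)^2\le\|\mb v\|_2^2 .
\end{equation}
The \emph{norm} of the frame and the region that it \emph{covers} are
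\[
\|v\|_F=\|\mb v\|_1+n\sum_i\nu_i|\bar a_i^Tv|\qquad\text{and}\qquad P_F=\{x\in P:\|x-x_F\|_F\le R\}.
\]
\end{definition}

Since $\ma$ has rank $n$, so does $\mb$.

\subsection{Trackers}\label{sec:trackdef}

We measure movement by
\[
d(\alpha,\alpha')=\frac{(\alpha-\alpha')^2}{1+|\alpha|+|\alpha'|}.
\]
This function is $3$-Lipschitz in each argument and is at most $|\alpha-\alpha'|$.

Consider points $x_0=0,x_1,\dots,x_T$, where $1\le T<2^h$ and $h=O(\ell)$. A \emph{dyadic interval} is an interval $[j2^l,(j+1)2^l]\subseteq[0,T]$ with integers $j,l\ge0$. There are at most $2T$ of them, and they have at most $h$ different lengths. The binary expansion of $t$ splits $[0,t]$ into at most $h$ of them. The \emph{variation} of a matrix $\mc$ along the sequence is
\[
V(\mc)=\sum_{[t,t']\text{ dyadic}}\ \sum_i d\big((\mc x_t)_i,(\mc x_{t'})_i\big).
\]

\begin{definition}[Tracker]
A \emph{tracker} is given an integer $1\le\rho\le n$, a matrix $\mc\in\R^{m'\times n}$ with $m'\le M$ and at most $k$ nonzeros per row, and a matrix $\mb$ of rank $n$ with $\ot(n)$ rows. These satisfy $\mc^T\mc\preceq\chi\mb^T\mb$ with $\chi=\ot(m'/n)$. It then receives $x_1,\dots,x_T$ one at a time. This sequence is independent of the tracker's random choices and satisfies $V(\mb)=\ot(n)$. After receiving $x_t$, the tracker updates an explicitly stored vector so that it is within $2h\rho$ of $\mc x_t$ in every coordinate.
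\end{definition}

We prove the following theorem in Section~\ref{sec:track}.

\begin{theorem}[Tracking]\label{thm:track}
There are trackers that w.h.p.\ are correct and have the following total running times.
\begin{enumerate}
\item[(a)] $\ot\big(m'k(\rho+n/\rho^{3/2})+(T+n)n^2\big)$, without fast matrix multiplication.
\item[(b)] $\ot\big(m'k\rho+m'n^{1+\epsilon}/\rho^2+Tn^{O_\epsilon(1)}\big)$ for any fixed $\epsilon>0$, provided that $V(\mc)=\ot(m')$.
\end{enumerate}
\end{theorem}

\subsection{The Centering Routine}\label{sec:routine}

Our goal in the rest of this section is the following result.

\begin{theorem}[Centering]\label{thm:center}
Let $F$ be a frame and let $\pi$ be a probability distribution on the rows. W.h.p.\ $\code{centering}(F,\pi)$ returns $x^+\in P_F$ such that $s_i(x^+)\ge s_i(x_F)/2$ for all $i$, and
\[
\sum_i\pi_i\frac{s_i(x)}{s_i(x^+)}=O(\ell^2)\qquad\text{for all }x\in P_F .
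\]
The constant in this bound is absolute. Using tracker (a) or (b) respectively, the running time is
\[
\mathcal T_a=\ot\big(n^{2/5}\,\nnz(\ma)+n^{5.4}\big)\quad\text{or}\quad
\mathcal T_b=\ot\big(\nnz(\ma)^{2/3}(mn)^{1/3}n^\epsilon+n^{O_\epsilon(1)}\big).
\]
\end{theorem}

We translate and rescale the rows so that $x_F=0$ and $s_i(x)=1+a_i^Tx$. We use $\|\mb x\|_2$ as the Euclidean norm on $\R^n$ and let $X=\{x:\|\mb x\|_2\le3R\}$. By \eqref{eq:frame} we have $|a_i^Tx|\le3R$ on $X$. Given an integer $1\le\rho\le n$, we set
\begin{gather*}
\Theta=3R\ln(1+3R),\qquad\Theta'=\Theta\big(1+\ln(2+3R)\big),\qquad T_0=\big\lceil\rho+28R(\Theta'+1)/\rho^2\big\rceil,\\
\iota=\frac1{28RT_0},\qquad h=\lceil\log_2(T_0+1)\rceil,\qquad W=4h\rho+1,\qquad\Gamma=4+10h(\ell+2).
\end{gather*}
Since $R\le M^2$, we have $h=O(\ell)$ and $\Gamma=O(\ell^2)$ with absolute constants.

The routine draws one sample from $\nu$ and one from $\pi$, whose averages we denote by $\hE_\nu$ and $\hE_\pi$. It also keeps weights $w$ on the rows and draws a fresh sample from them in each round. The samples are taken large enough for Lemma~\ref{lem:sample} to apply to the following functions of $(x,x')\in X\times X$. Requirement (S3) is imposed only when we use tracker (b).

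\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Distribution & Function & $\eta$ & Sample size\\ \hline\hline
(S1) & $\nu$ & $|a_i^Tx|$ & $1$ & $\ot(nR)$\\ \hline
(S2) & $\nu$ & $\min\{1,s_i(x)_-\}$ & $1/T_0$ & $\ot(nT_0)$\\ \hline
(S3) & $\nu$ & $d(a_i^Tx,a_i^Tx')$ & $1/T_0$ & $\ot(nRT_0)$\\ \hline
(S4) & $\pi$ & $s_i(x)_+/(1+s_i(x')_+)$ & $1$ & $\ot(nR)$\\ \hline
(S5) & $w/\|w\|_1$ & $\min\{1,s_i(x)_-\}$ & $1/\rho$ & $\ot(n\rho)$\\ \hline
\end{tabular}
\end{center}

Let $Q_0\subseteq X$ be the set of $x$ such that
\[
\|\mb x\|_1+n\,\hE_\nu|a_i^Tx|\le3R
\]
and $s_i(x)\ge0$ for every row $i$ in the samples from $\nu$ and $\pi$.

Let $\psi(\alpha)=(1+|\alpha|)\ln(1+|\alpha|)-|\alpha|$. Then $\psi''(\alpha)=1/(1+|\alpha|)$ and $0\le\psi(\alpha)\le|\alpha|\ln(1+|\alpha|)$. We define the convex functions
\[
\Psi_0(x)=\sum_j\psi\big((\mb x)_j\big)+n\,\hE_\nu\psi(a_i^Tx),\qquad
\Psi(x)=\Psi_0(x)-\Theta\,\hE_\pi\ln\big(1+s_i(x)\big).
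\]
On $Q_0$ we have $0\le\Psi_0\le\Theta$, and the values of $\Psi$ lie in an interval of length $\Theta'$.

\begin{center}
\begin{tabular}{|l|}
\hline
$x^+=\code{centering}(F,\pi)$\\ \hline\hline
1. Draw the samples from $\nu$ and $\pi$. Set $Q:=Q_0$, $t:=0$, $x_0:=0$ and $w_i:=1$ for all $i$.\\ \hline
2. For $r=1,\dots,\rho$:\\ \hline
2a. \ Draw a sample from $w/\|w\|_1$ and add its constraints $s_i(x)\ge0$ to $Q$.\\ \hline
2b. \ Set $t:=t+1$. Find $x_t\in Q$ with $\langle\nabla\Psi(x_t),x-x_t\rangle\ge-\iota$ for all $x\in Q$.\\ \hline
2c. \ If some $s_i(x_t)<-W$, take the least such $i$, add $s_i(x)\ge0$ to $Q$, and go to 2b.\\ \hline
2d. \ Set $x^{(r)}:=x_t$. Double $w_i$ for every $i$ with $s_i(x_t)<-1$.\\ \hline
3. Output $x^+=\frac1{\Gamma\rho}\sum_{r=1}^\rho x^{(r)}$.\\ \hline
\end{tabular}
\end{center}

The trackers are used only to carry out step 2c quickly. We first analyze the routine as written.

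\subsection{Properties of the Iterates}\label{sec:iterates}

\begin{lemma}[Feasible Sets]\label{lem:sets}
At all times
$\{x:\|\mb x\|_2\le\frac12\}\subseteq P_F\subseteq Q\subseteq\{x:\|x\|_F\le7R\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:frame}, the unit ball lies in $P$ and $\|x\|_F\le(\sqrt R+n)\|\mb x\|_2\le2R\|\mb x\|_2$. This gives the first inclusion. If $x\in P_F$, then $x\in X$, and (S1) gives $\|\mb x\|_1+n\hE_\nu|a_i^Tx|\le2R+n\le3R$. All other constraints of $Q$ are constraints of $P$, so $x\in Q$. Finally, if $x\in Q_0$, then (S1) gives $\|x\|_F\le6R+n\le7R$.
\end{proof}

Next we bound the number of iterates and how far they move.

\begin{lemma}[Movement]\label{lem:move}
The routine computes $T\le T_0$ iterates, and $V(\mb)=\ot(n)$ along them. If (S3) is imposed and $\mc$ consists of the rows of a class of size $m'$, then $V(\mc)=\ot(m')$.
\end{lemma}

\begin{proof}
Let $D(x,x')=\sum_jd((\mb x)_j,(\mb x')_j)+n\hE_\nu d(a_i^Tx,a_i^Tx')$. Between $\alpha$ and $\alpha'$ we have $\psi''\ge1/(1+|\alpha|+|\alpha'|)$. Also, $Q$ only shrinks, so each later iterate is an admissible choice of $x$ in step 2b. Taylor's theorem then gives, for $1\le t<t'$,
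\begin{equation}\label{eq:growth}
\Psi(x_{t'})-\Psi(x_t)\ge\langle\nabla\Psi(x_t),x_{t'}-x_t\rangle+\tfrac12D(x_t,x_{t'})\ge\tfrac12D(x_t,x_{t'})-\iota .
\end{equation}

Suppose that step 2c adds row $i$ at time $t$. Then $\|\mb(x_{t+1}-x_t)\|_2\ge a_i^T(x_{t+1}-x_t)>W\ge\rho$. The coordinates of $\mb x_t$ and $\mb x_{t+1}$ are at most $3R$ in absolute value, so $D(x_t,x_{t+1})\ge\rho^2/(7R)$. Hence $\Psi$ increases by at least $\rho^2/(28R)$. At most $\rho$ iterates lead to step 2d instead, and the moves after them decrease $\Psi$ by at most $\rho\iota\le1$ in total. So step 2c adds at most $28R(\Theta'+1)/\rho^2$ rows, and $T\le T_0$.

Now sum $D(x_t,x_{t'})$ over the dyadic intervals $[t,t']$ of one length. The interval with $t=0$ contributes at most $3R$, because $d(0,\alpha)\le|\alpha|$. For the others, \eqref{eq:growth} telescopes to at most $2\Theta'+2T\iota$. The sum over all dyadic intervals is therefore at most $h(3R+2\Theta'+2)=\ot(n)$. This bounds $V(\mb)$. Under (S3) it also gives
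\[
\frac{V(\mc)}{qm'}\le\sum_{[t,t']\text{ dyadic}}\E_\nu\, d(a_i^Tx_t,a_i^Tx_{t'})\le\frac2n\cdot\ot(n)+\frac{2T}{T_0}=\ot(1).\qedhere
\]
\end{proof}

The logarithmic term in $\Psi$ makes every iterate roughly central.

\begin{lemma}[Centrality]\label{lem:central}
For all $t\ge1$ and $x\in P_F$ we have $\sum_i\pi_i\,s_i(x)/(1+s_i(x_t)_+)\le7$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sets} we have $x\in Q$. Step 2b and the convexity of $\Psi_0$ give
\[
\Theta\,\hE_\pi\frac{s_i(x)-s_i(x_t)}{1+s_i(x_t)}\le\langle\nabla\Psi_0(x_t),x-x_t\rangle+\iota\le\Psi_0(x)-\Psi_0(x_t)+\iota\le2\Theta .
\]
The sampled rows have nonnegative slacks at $x$ and $x_t$. Hence $\hE_\pi\,s_i(x)/(1+s_i(x_t))\le3$, and the claim follows from (S4).
\end{proof}

\subsection{Centering Using a Tracker}\label{sec:centerproof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
\emph{Correctness.} The point $x^{(r)}$ satisfies all constraints sampled in round $r$. By (S5), the rows doubled in that round carry at most a $1/\rho$ fraction of the weight. So the final total weight is at most $m(1+1/\rho)^\rho\le em$, and no row is doubled more than $\ell+2$ times. Since $s_i(x^{(r)})\ge-W$ in every round,
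\[
\frac1\rho\sum_rs_i(x^{(r)})_-\le1+\frac{W(\ell+2)}\rho\le1+5h(\ell+2)=\frac\Gamma2-1 .
\]
Put $\sigma_i=\frac1\rho\sum_rs_i(x^{(r)})_+$. Then
\[
\Gamma s_i(x^+)=\Gamma-1+\frac1\rho\sum_rs_i(x^{(r)})\ge\frac\Gamma2+\sigma_i .
\]
Thus $s_i(x^+)\ge1/2$. By Lemma~\ref{lem:sets}, $\|x^+\|_F\le7R/\Gamma\le R$, so $x^+\in P_F$. Moreover, by convexity,
\[
\frac1{s_i(x^+)}\le\frac\Gamma{1+\sigma_i}\le\frac\Gamma\rho\sum_r\frac1{1+s_i(x^{(r)})_+}.
\]
Lemma~\ref{lem:central} now gives $\sum_i\pi_is_i(x)/s_i(x^+)\le7\Gamma$ for all $x\in P_F$.

\emph{Step 2b.} For $x,x'\in Q$, the second derivative of $\theta\mapsto\Psi(x'+\theta(x-x'))$ on $[0,1]$ is at most $G=36R^2(1+n+\Theta)$. By Lemma~\ref{lem:sets} we can use (T5) to find $x_t$ that minimizes $\Psi$ over $Q$ to within $\iota^2/(2G)$. Taking $\theta=\iota/G$ gives
\[
-\frac{\iota^2}{2G}\le\frac\iota G\langle\nabla\Psi(x_t),x-x_t\rangle+\frac{\iota^2}{2G},
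\]
which is the condition in step 2b. Let $N_s\ge n^2$ bound the number of rows that are ever sampled or added. An oracle call costs $\ot(nN_s)$, so all executions of step 2b cost $\ot(T_0n^2N_s)$.

\emph{Step 2c.} We run one tracker for each class. By \eqref{eq:frame} we may take $\chi=qm'/n$, and Lemma~\ref{lem:move} supplies the variation bounds. As the trackers update their vectors, we maintain the list of rows whose estimated slack is below $-2h\rho-1$. In step 2c we compute the exact slack of each listed row.

Every row with $s_i(x_t)<-W$ is listed, so this carries out step 2c exactly as written. The iterates of the routine as written depend only on its samples, and not on the random choices of the trackers. The trackers are correct w.h.p.\ on that sequence, and by induction on $t$ they receive exactly that sequence.

Every listed row has $s_i(x_t)<-1$. By (S2), the listed rows have $\nu$-measure at most $1/T_0$. By \eqref{eq:rowcost}, computing their slacks costs $\ot(\nnz(\ma))$ over all iterates.

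\emph{Total cost.} Steps 2a and 2d cost $\ot(\rho\,\nnz(\ma)+N_s)$ in total. The products $m'k$ sum to at most $2\,\nnz(\ma)$ over the classes.

For tracker (a) take $\rho=\lceil n^{2/5}\rceil$. Then $T_0=\ot(n^{6/5})$ and $N_s=\ot(n^2+nT_0+n\rho^2)=\ot(n^{11/5})$. So $T_0n^2N_s=\ot(n^{27/5})$, and we obtain $\mathcal T_a$.

For tracker (b) the total is $\ot(\rho\,\nnz(\ma)+mn^{1+\epsilon}/\rho^2+n^{O_\epsilon(1)})$. Taking $\rho=\lceil(mn/\nnz(\ma))^{1/3}\rceil$ gives $\mathcal T_b$.
\end{proof}

\section{Computing Frames}\label{sec:frames}

We now use centering to replace a frame by a better one. We alternate between centering for given weights and computing Lewis weights at the resulting point. This process does not need to converge. A telescoping product shows that every row is well served in at least one of $O(\ell)$ rounds, and we combine all the rounds. The telescoping argument is adapted from the John ellipsoid algorithm of Cohen, Cousins, Lee and Yang \cite{CCLY19}, where the center is fixed.

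\begin{center}
\begin{tabular}{|l|}
\hline
$F'=\code{computeFrame}(F)$\\ \hline\hline
1. Set $J=\lceil6\ell\rceil$, $\beta=3(J+1)$ and $u^{(0)}=n\nu$.\\ \hline
2. For $k=1,\dots,J+1$:\\ \hline
2a. \ Let $x^{(k)}=\code{centering}(F,u^{(k-1)}/\|u^{(k-1)}\|_1)$ and $z^{(k)}_i=u^{(k-1)}_i/s_i(x^{(k)})$.\\ \hline
2b. \ Compute $u^{(k)}$ by applying (T1) to the rows $z_i^{(k)}a_i^T$. Let $\tau_i^{(k)}=u_i^{(k)}/z_i^{(k)}$.\\ \hline
3. Let $\bar x$ be the average of $x^{(1)},\dots,x^{(J+1)}$. Let $\tau^{(0)}_i=s_i(\bar x)$ and $U=\sum_{k=0}^J\|u^{(k)}\|_1$.\\ \hline
4. Draw $N=\lceil CU\beta^2\ell\rceil$ independent pairs $(k,i)$, $0\le k\le J$, with probabilities $u_i^{(k)}/U$.\\ \hline
5. Output $F'=(\bar x,\mb')$, where $\mb'$ has a row $\beta a_i^T/\tau_i^{(k)}$ for each pair drawn.\\ \hline
\end{tabular}
\end{center}

Here $C\ge2$ is the constant in (T2).

\begin{theorem}[Improving a Frame]\label{thm:frame}
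Let $R=C_0n\ell^7$ for a large constant $C_0$. Let $F$ be a frame for $P$ and fix $p\in P_F$. W.h.p.\ $\code{computeFrame}(F)$ returns a frame $F'$ for $P$ with $\|p-x_{F'}\|_{F'}\le R/3$. It runs in time $\ot(\mathcal T_a)$ or $\ot(\mathcal T_b)$.
\end{theorem}

\begin{proof}
The running time follows from Theorem~\ref{thm:center} and (T1). Rescale the rows so that $s_i(x_F)=1$, and define
\[
v_{ki}=a_i/\tau_i^{(k)},\qquad\mh=\sum_{k=0}^J\sum_iu_i^{(k)}v_{ki}v_{ki}^T .
\]
We first show that
\begin{equation}\label{eq:lev}
\|v_{ki}\|_{\mh^{-1}}\le\beta\qquad\text{for all $i$ and all }0\le k\le J .
\end{equation}
For $k\ge1$, the terms of $\mh$ with index $k$ sum to $\sum_i(z_i^{(k)})^2a_ia_i^T/u_i^{(k)}$. So (T1) gives $\|a_i\|_{\mh^{-1}}\le\sqrt2\,\tau_i^{(k)}$, which proves \eqref{eq:lev} for these $k$.

For $k=0$, fix a row $i$. Theorem~\ref{thm:center} and \eqref{eq:frame} give $\frac12\le s_i(x^{(k)})\le1+R$ in every round. Hence $z_i^{(1)}\ge1/(qm(1+R))\ge M^{-5}$ and $z_i^{(J+1)}\le4$. It follows that
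\[
\prod_{k=1}^J\frac{\tau_i^{(k)}}{s_i(x^{(k+1)})}=\prod_{k=1}^J\frac{z_i^{(k+1)}}{z_i^{(k)}}\le4M^5\le2^J .
\]
So some $k\in\{1,\dots,J\}$ has $\tau_i^{(k)}\le2s_i(x^{(k+1)})\le2(J+1)s_i(\bar x)$. Thus $\|a_i\|_{\mh^{-1}}\le\beta s_i(\bar x)$, which completes the proof of \eqref{eq:lev}.

By \eqref{eq:lev} and (T2), w.h.p.\ $\mb'^T\mb'\succeq\beta^2\frac N{2U}\mh\succeq\beta^2\mh$. The first condition in \eqref{eq:frame} holds for $F'$ because $|v_{0i}^Tv|\le\beta\|v\|_{\mh}$. The second holds because $\mh\succeq n\sum_i\nu_iv_{0i}v_{0i}^T$. Also $U=O(n\ell)$, so $N=O(n\ell^4)\le R$. Hence $F'$ is a frame.

It remains to bound the norm of $v=p-\bar x$. Let $S=\sum_{k=0}^J\sum_iu_i^{(k)}|v_{ki}^Tv|$. Both $p$ and $\bar x$ lie in $P_F$, and $|a_i^Tv|\le s_i(p)+s_i(\bar x)$. Since $\|u^{(k-1)}\|_1\le2n$, Theorem~\ref{thm:center} bounds the contribution of each $k\ge1$ to $S$ by
\[
\sum_iz_i^{(k)}\big(s_i(p)+s_i(\bar x)\big)=O(n\ell^2).
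\]
For $k=0$ we use $u_i^{(0)}/\tau_i^{(0)}\le(J+1)z_i^{(1)}$ and the same bound. Hence $S=O(n\ell^3)$.

Let $\phi=\max_{k,i}|v_{ki}^Tv|$. By \eqref{eq:lev}, $\phi^2\le\beta^2\|v\|_{\mh}^2\le\beta^2\phi S$, so $\phi\le\beta^2S$. The vector $v$ is determined before step 4. Therefore $\|\mb'v\|_1/\beta$ is a sum of $N$ independent variables in $[0,\beta^2S]$, and its mean is $NS/U=O(\beta^2\ell S)$. By the Chernoff bound it is $O(\beta^2\ell S)$ w.h.p. We conclude that
\[
\|v\|_{F'}\le\|\mb'v\|_1+S=O(\beta^3\ell S)=O(n\ell^7).
\]
The constant here does not depend on $C_0$, as long as $R\le M^2$. We choose $C_0$ so that the bound is at most $R/3$, and then choose $M_0$ so that $R\le M^2$.
\end{proof}

\section{Tracking the Slacks}\label{sec:track}

Here we prove Theorem~\ref{thm:track}. Section~\ref{sec:common} sets up what the two trackers share. Sections~\ref{sec:ta} and~\ref{sec:tb} prove parts (a) and (b).

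\subsection{Dyadic Increments}\label{sec:common}

When $x_{t'}$ arrives, we process each dyadic interval $I=[t,t']$ that ends at $t'$. Let
\[
\mL=\mc\mb^+,\qquad v=\mb(x_{t'}-x_t),\qquad\Delta=\mc(x_{t'}-x_t)=\mL v .
\]
We compute $\mb^+$ once and compute each $v$ explicitly, in total time $\ot((T+n)n^2)$. We never form $\mL$. To \emph{read} row $i$ means to compute $\Delta_i$ exactly, which takes $O(k)$ time.

For each interval we will produce a sparse \emph{record} $\widetilde\Delta$ with $\|\widetilde\Delta-\Delta\|_\infty\le2\rho$. The stored vector is the sum of the records of the intervals in the binary decomposition of $[0,t']$, so its error is at most $2h\rho$. Each record enters and leaves this sum at most once. It therefore suffices to bound the time needed to produce the records.

The next lemma is the usual Rademacher--Menshov chaining argument, applied to $d$.

\begin{lemma}[Maximal Inequality]\label{lem:max}
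For any matrix $\mc$ with $m'$ rows, $\sum_i\max_t|(\mc x_t)_i|\le m'+3hV(\mc)$.
\end{lemma}

\begin{proof}
It suffices to treat a single row. Let $V$ be its variation and let $\alpha$ be its maximum absolute value, attained at time $t$. Split $[0,t]$ into at most $h$ dyadic intervals. Cauchy--Schwarz gives $\alpha^2\le h(1+2\alpha)V$. So $\alpha\le1$ or $\alpha\le3hV$.
\end{proof}

Let the \emph{scale} $Y_j$ be the least power of two that is at least $1+2\max_t|(\mb x_t)_j|$, where the maximum is over the points received so far. Scales start at $1$ and only increase. For the interval $I$ being processed, let $D_I=\sum_jv_j^2/Y_j$. We have $|v_j|\le Y_j$, and
\begin{equation}\label{eq:budget}
\sum_jY_j=\ot(n),\qquad\sum_ID_I=\ot(n),\qquad\sum_jY_j\|\mL e_j\|_2^2=\ot(m').
\end{equation}
The first bound is Lemma~\ref{lem:max} applied to $\mb$. The second holds because $\sum_ID_I\le V(\mb)$. The third follows from the first and $\|\mL e_j\|_2^2\le\chi\|\mb\mb^+e_j\|_2^2\le\chi$. In particular, each scale changes $O(\ell)$ times.

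By Cauchy--Schwarz, $\Delta_i^2\le D_I\sum_jY_j\mL_{ij}^2$. If we knew the sums $\sum_jY_j\mL_{ij}^2$ at all times, then \eqref{eq:budget} would allow us to read only $\ot(m'n/\rho^2)$ rows. The trackers have to cope with the fact that these sums change whenever a scale does.

\subsection{Tracking with Heavy Hitters}\label{sec:ta}

The first tracker finds the large entries of $\mL$ in advance. It accounts for the small entries by an occasional pass over $\mc$.

\begin{proof}[Proof of Theorem~\ref{thm:track}(a)]
\emph{Preprocessing.} Let $\lambda_i^T$ be row $i$ of $\mL$. Using (T3), compute numbers $g_i$ with $\|\lambda_i\|_2\le g_i\le4\|\lambda_i\|_2$, and let $\bar g_i=\max\{1,g_i\}$. By \eqref{eq:budget}, $\sum_i\bar g_i^2=\ot(m')$.

Apply (T4) to $\lambda_i/\bar g_i$, with $\xi$ the largest power of two that is at most $1/(3\bar g_i\sqrt\rho)$. Rows with the same $\xi$ share the matrix $\mF$, and there are $O(\ell)$ values of $\xi$. Once $\mb^+\mF^T$ is known, row $i$ takes time $\ot(k\rho\bar g_i^2)$. If $\xi^{-2}>n$, we instead compute $\lambda_i$ exactly, in time $\ot(kn)$. The total time is $\ot(m'k\rho+n^3)$.

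We now know every entry of $\mL$ to within $1/(3\sqrt\rho)$. Discard the estimates of absolute value below $2/(3\sqrt\rho)$. This leaves a matrix $\widehat\mL$ with $\ot(m'\rho)$ nonzeros, which we store by columns, such that
\[
|\widehat\mL_{ij}-\mL_{ij}|\le\rho^{-1/2}\qquad\text{and}\qquad|\widehat\mL_{ij}|\le2|\mL_{ij}| .
\]

\emph{Refreshes.} A \emph{refresh} uses (T3) to compute, for all $i$, a number $\kappa_i^0$ between $\sum_jY_j\mL_{ij}^2$ and $16$ times that sum. It takes time $\ot(m'k+n^2)$. Let $S$ be the set of coordinates whose scale has changed since the last refresh. We refresh at the start, and whenever a new point makes $\sum_{j\in S}Y_j$ exceed $\rho^{3/2}$. A scale at least doubles when it changes, so $\sum_jY_j$ grows by at least $\rho^{3/2}/2$ between refreshes. By \eqref{eq:budget} there are $\ot(1+n/\rho^{3/2})$ refreshes.

We keep the rows in a search tree ordered by
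\[
\kappa_i=\kappa_i^0+\sum_jY_j\widehat\mL_{ij}^2 .
\]
Outside refreshes this costs $\ot(m'\rho)$ in total, since each scale changes $O(\ell)$ times. By \eqref{eq:budget}, $\sum_i\kappa_i=\ot(m')$ at all times.

\emph{Records.} For an interval $I$, we read every row with $\kappa_iD_I>\rho^2$ and record its value. For all other rows we record $0$. To bound the error, put $\lambda'_j=\widehat\mL_{ij}$ for $j\in S$ and $\lambda'_j=\mL_{ij}$ for $j\notin S$. Then $\sum_jY_j(\lambda'_j)^2\le\kappa_i$, so
\[
|\Delta_i|\le\Big|\sum_j\lambda'_jv_j\Big|+\rho^{-1/2}\sum_{j\in S}Y_j\le\sqrt{\kappa_iD_I}+\rho .
\]
Thus each unread row has $|\Delta_i|\le2\rho$. The number of reads is at most $\sum_I\sum_i\kappa_iD_I/\rho^2=\ot(m'n/\rho^2)$. Adding the costs proves the claim.
\end{proof}

\subsection{Tracking with Sketched Buckets}\label{sec:tb}

The second tracker needs no refreshes. It compresses groups of $\rho^2$ rows to $O(\ell)$ rows each. The result is small enough to multiply by $\mb^+$ explicitly. When a group moves, the tracker looks for the rows responsible, starting with those that have moved most in the past.

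\begin{proof}[Proof of Theorem~\ref{thm:track}(b)]
\emph{Buckets.} We start with a partition of the rows into $\lceil m'/\rho^2\rceil$ \emph{buckets} of size at most $\rho^2$. The \emph{priority} $\mu_i$ of row $i$ is the largest $|\widetilde\Delta_i|$ recorded so far, and is initially $0$. After each interval, while some bucket $G$ with $|G|\ge2$ has $\sum_{i\in G}\mu_i>\rho^3$, we split $G$ into two halves by row index. Each bucket keeps its rows in decreasing order of priority, with ties broken by index.

When a bucket $G$ is created, it draws its own matrix $\mP_G$ as in (T3). If $|G|=1$ we take $\mP_G=1$. Let $\mc_G$, $\mL_G$ and $\Delta_G$ be the restrictions to the rows in $G$. The \emph{sketch} of $G$ is
\[
\mz_G=(\mP_G\mc_G)\mb^+=\mP_G\mL_G .
\]
A new bucket is \emph{waiting}. Let $K$ be as in (T6). Whenever at least $n^K$ buckets are waiting, we compute the sketches of the oldest $n^K$ of them together, and these buckets become \emph{ready}. We keep the ready buckets in a search tree ordered by
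\[
\kappa_G=\sum_jY_j\|\mz_Ge_j\|_2^2 .
\]
An interval is processed as follows.

\begin{center}
\begin{tabular}{|l|}
\hline
$\widetilde\Delta=\code{recordInterval}(I)$\\ \hline\hline
1. Set $\widetilde\Delta:=0$. Read all rows of the waiting buckets.\\ \hline
2. For each ready bucket $G$ with $\kappa_GD_I>\rho^2/4$:\\ \hline
2a. \ Compute $\zeta$ with $\|\zeta-\mz_Gv\|_2\le\rho/8$.\\ \hline
2b. \ If $G=\{i\}$, set $\widetilde\Delta_i:=\zeta$.\\ \hline
2c. \ Otherwise, while $\|\zeta\|_2>\rho/4$ and $G$ has unread rows,\\
\hphantom{2c. \ }read the next row $i$ of $G$ and set $\zeta:=\zeta-\Delta_i\mP_Ge_i$.\\ \hline
3. For each row $i$ that was read and has $|\Delta_i|>\rho$, set $\widetilde\Delta_i:=\Delta_i$.\\ \hline
\end{tabular}
\end{center}

For step 2a, draw $j$ with probability $p_j=v_j^2/(Y_jD_I)$. The vector $\mz_Ge_jv_j/p_j$ has mean $\mz_Gv$, and its expected squared norm is at most $\kappa_GD_I$. It has $O(\ell)$ coordinates. A median of means in each coordinate, with fresh samples, gives $\zeta$ w.h.p.\ in time $\ot(\kappa_GD_I/\rho^2)$.

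\emph{Correctness.} Call an entry $\widetilde\Delta_i$ \emph{ideal} if it equals $\Delta_i$ when $|\Delta_i|>\rho$ and equals $0$ otherwise. Consider the buckets and row orders that arise if all entries for rows in buckets of size at least two are ideal. They depend only on $\mc$ and the input sequence. So we may assume that (T3) holds for each of these buckets $G$ on the following $M^{O(1)}$ vectors: the columns of $\mL_G$, and, for each interval, the restrictions of $\Delta_G$ to the suffixes of the row order. We show by induction over the intervals that those entries are indeed ideal.

This is clear for waiting buckets. If a ready bucket is skipped in step 2, then Cauchy--Schwarz gives
\[
\|\Delta_G\|_2\le2\|\mz_Gv\|_2\le2\sqrt{\kappa_GD_I}\le\rho ,
\]
so its zero entries are ideal. During step 2c, let $\Delta'$ be $\Delta_G$ with the rows already read set to zero. Then $\|\zeta-\mP_G\Delta'\|_2\le\rho/8$ throughout the loop. When the loop stops, $\|\Delta'\|_2\le2(\rho/4+\rho/8)<\rho$, so again all entries are ideal. This completes the induction. Ideal entries have error at most $\rho$, and the entries set in step 2b have error at most $\rho/8$.

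\emph{Number of reads.} Suppose step 2c reads $r\ge1$ rows of $G$ for $I=[t,t']$. Let $G'$ be the suffix that begins with the last row read, and let $\alpha=\|\Delta_{G'}\|_2$. The loop did not stop before that row, so $\alpha>\frac12(\rho/4-\rho/8)=\rho/16$.

Put $\mu=\rho^3/r$. Since $r\le\rho^2$, we have $\mu\ge\rho$. The priorities in $G$ are sorted and sum to at most $\rho^3$, so $\mu_i\le\mu$ for all $i\in G'$. All earlier entries for these rows were ideal. Their increments over the intervals processed earlier are therefore at most $\mu$ in absolute value. Splitting $[0,t]$ into such intervals gives $|(\mc x_t)_i|\le h\mu$ for $i\in G'$. Hence
\[
\sum_{i\in G'}d\big((\mc x_t)_i,(\mc x_{t'})_i\big)\ge\frac{\alpha^2}{3h\mu+\alpha}\ge\frac{(\rho/16)^2}{4h\mu}=\frac r{1024\,h\rho},
\]
where the second inequality uses that $\alpha^2/(3h\mu+\alpha)$ increases with $\alpha$. Summing over buckets and intervals, step 2c makes at most $1024\,h\rho\,V(\mc)=\ot(m'\rho)$ reads. Together with the updates of priorities and row orders, they cost $\ot(m'k\rho)$. The reads in step 1 cost $\ot(Tn^K\rho^2k)=\ot(Tn^{K+3})$.

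\emph{Cost of the sketches.} While row $i$ is in a bucket of size at least two, $\mu_i\le2\max_t|(\mc x_t)_i|$. These bounds sum to $\ot(m')$ by Lemma~\ref{lem:max}. The splitting process has depth $O(\ell)$, and the buckets at one depth are disjoint. So there are $\ot(m'/\rho^3)$ splits, and $\ot(1+m'/\rho^2)$ buckets are ever created.

Forming $\mP_G\mc_G$ takes time $\ot(k|G|+n)$, and each row belongs to $O(\ell)$ buckets over time. A batch of sketches needs $\ot(1)$ products of the shape in (T6), which is $\ot(n^{1+\epsilon})$ time per bucket. Maintaining $\kappa_G$ under all changes of scales takes $\ot(n)$ time per bucket.

Finally, (T3) and \eqref{eq:budget} give $\sum_G\kappa_G\le4\sum_jY_j\|\mL e_j\|_2^2=\ot(m')$ at all times. So step 2a costs $\ot(\sum_ID_I\,m'/\rho^2)=\ot(m'n/\rho^2)$ in total. Adding the costs proves the claim.
\end{proof}

\section{The Algorithm}\label{sec:alg}

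We now combine the previous sections. The algorithm first improves a trivial frame until it covers $x^*$. It then alternates between lowering $\gamma$ and restoring the frame.

\begin{center}
\begin{tabular}{|l|}
\hline
$x=\code{solveLP}(\ma,b,c,x_{\rm in},r_1,r_2,\delta)$\\ \hline\hline
1. Set $\gamma:=c^Tx_{\rm in}+r_2\|c\|_2$ and $F:=\big(x_{\rm in},\frac{\sqrt n}{r_1}\mathbf I\big)$.\\ \hline
2. Repeat $\lceil\log_2(r_2/r_1)\rceil$ times: $F:=\code{computeFrame}(F)$.\\ \hline
3. Repeat $\lceil2(1+qR/n)\ln(2/\delta)\rceil$ times, writing $F=(x_F,\mb)$:\\ \hline
3a. \ Set $\gamma:=(\gamma+c^Tx_F)/2$.\\ \hline
3b. \ Set $F:=\code{computeFrame}\big((x_F,2\mb)\big)$.\\ \hline
4. Output $x_F$.\\ \hline
\end{tabular}
\end{center}

\begin{theorem}[Main Result]\label{thm:main}
Suppose that the feasible region of \eqref{eq:lp} contains the ball of radius $r_1$ about a given point $x_{\rm in}$ and lies in the ball of radius $r_2$ about it. Let $\delta\in(0,1)$ and $L=\log_2(2r_2/(r_1\delta))$. W.h.p.\ $\code{solveLP}$ returns a feasible $x$ with $c^Tx\le c^Tx^*+\delta r_2\|c\|_2$. For every fixed $\epsilon>0$ it can be implemented in time
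\[
\ot\Big(\big(\nnz(\ma)^{2/3}(mn)^{1/3}n^\epsilon+n^{O_\epsilon(1)}\big)L\Big)\le\ot\Big(\big(n^{1/3+\epsilon}\,\nnz(\ma)+n^{O_\epsilon(1)}\big)L\Big).
\]
Without fast matrix multiplication it can be implemented in time $\ot\big((n^{2/5}\,\nnz(\ma)+n^{5.4})L\big)$.
\end{theorem}

\begin{proof}
There are $\ot(L)$ calls to $\code{computeFrame}$. The running times follow from Theorem~\ref{thm:frame} and $m\le\nnz(\ma)$.

In step 1, $P$ is the feasible region of \eqref{eq:lp}. Every row, including the objective row, has $s_i(x_{\rm in})\ge r_1\|a_i\|_2$. So $F$ is a frame, and $\|v\|_F\le2n\|v\|_2/r_1$ for all $v$.

For step 2, let $p_k=x_{\rm in}+\min\{1,2^kr_1/r_2\}(x^*-x_{\rm in})\in P$. We claim that after $k$ repetitions, both $x_{\rm in}$ and $p_k$ are within distance $R/3$ of $x_F$ in the norm of $F$. For $k=0$ this holds because $2n\le R/3$. If it holds for $k$, write $p_{k+1}=(1+\theta)p_k-\theta x_{\rm in}$ with $\theta\in[0,1]$. The triangle inequality gives $p_{k+1}\in P_F$. Theorem~\ref{thm:frame}, applied to $x_{\rm in}$ and to $p_{k+1}$, proves the claim for $k+1$. So after step 2 we have
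\begin{equation}\label{eq:inv}
x^*\in P\qquad\text{and}\qquad\|x^*-x_F\|_F\le R/3 .
\end{equation}

Step 3 preserves \eqref{eq:inv}. Indeed, $c^Tx^*\le c^Tx_F$, so $x^*$ stays in $P$ after step 3a. That step halves the slack of the objective row at $x_F$ and changes no other slack. Hence $(x_F,2\mb)$ is a frame for the new polytope, and its norm is at most twice the old norm. It therefore covers $x^*$, and Theorem~\ref{thm:frame} restores \eqref{eq:inv}.

Finally, the objective row has $\nu_i=1/q$. Its term in the norm in \eqref{eq:inv} shows that before step 3a
\[
\frac nq\cdot\frac{c^Tx_F-c^Tx^*}{\gamma-c^Tx_F}\le R,\qquad\text{so}\qquad\gamma-c^Tx_F\ge\frac{\gamma-c^Tx^*}{1+qR/n}.
\]
Thus each repetition multiplies $\gamma-c^Tx^*$ by at most $1-\frac1{2(1+qR/n)}$. This gap is initially at most $2r_2\|c\|_2$, so at the end it is at most $\delta r_2\|c\|_2$. The output is feasible and has $c^Tx_F<\gamma$.
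\end{proof}

The theorem also applies in the exact setting of \cite{LS13}.

\begin{corollary}[Integer Data]\label{cor:exact}
Suppose that \eqref{eq:lp} has integer data, rank $n$ and bit complexity $L$, as defined in \cite{LS13}. Within the time bounds of Theorem~\ref{thm:main} one can, with constant probability, find the active constraints of an optimal solution or determine that the program is infeasible or unbounded.
\end{corollary}

\begin{proof}
We use the randomized linear time reduction in \cite[Appendix E]{LS13}. It produces a bounded program with integer data, $O(m)$ constraints, $O(n)$ variables, $O(\nnz(\ma))$ nonzeros, bit complexity $O(L)$, and an explicit integer interior point. With probability at least $1/2$, every feasible point whose cost is within $2^{-CL}$ of optimal yields the required answer after one matrix-vector product. Here $C$ is an absolute constant.

All slacks at the interior point are at least $1$, and all coefficients and feasible points are bounded by $2^{O(L)}$. So Theorem~\ref{thm:main} applies with $1/r_1$, $r_2$ and $1/\delta$ at most $2^{O(L)}$.
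\end{proof}

\appendix

\section{Technical Tools}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Choose a net of $M^{O(n)}$ points of $X$ such that each $x\in X$ has a net point $x'$ with $|f_i(x)-f_i(x')|\le\eta/6$ for all $i$. Let $N$ be the sample size. Fix a net point, and let $\mu$ and $\hat\mu$ be the expectation and the sample average there.

By the Chernoff bound, $\hat\mu>2\mu+\eta/2$ has probability at most $\exp(-N\eta/(6\phi))$. The event $\mu>2\hat\mu+\eta/2$ requires both $\mu>\eta/2$ and $\hat\mu<\mu/2$, so it has probability at most $\exp(-N\eta/(16\phi))$. For large $C$, a union bound shows that w.h.p.\ neither event occurs at any net point. Passing from $x'$ to $x$ adds at most $3\cdot\eta/6$ to the error in each inequality.
\end{proof}

\end{document}
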